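\documentclass{amsart}
\usepackage[top=2.8cm,left=2.8cm,right=2.8cm,bottom=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\an}{\mathrm{an}}

\begin{document}

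\title[Vanishing cycles at $p$ and triple products]{Vanishing cycles at $p$ and the integral Hodge conjecture for triple products}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that torsion in the cohomology of a variety can obstruct the integral Hodge conjecture on its cube. If $X$ is any smooth complex projective variety such that $\Z/p$ is a direct summand of $\HH^2(X,\Z)$ for some prime $p$, then $X\times X\times X$ carries a non-algebraic class of order $p$. The same holds for such a summand in any degree if $X$ has semistable reduction at $p$. In contrast with the product counter-examples of Benoist--Ottem and Shen, no genericity is needed: $X$ may be rigid, or defined over a number field.
\end{abstract}

\maketitle

\section{Introduction}

Unless another ground field is named, a variety is a connected smooth projective variety over $\C$. A class in $\HH^{2i}(X,\Z)$ is an integral Hodge class if its image in complex cohomology has type $(i,i)$. These classes form a group $\mathrm{Hdg}^{2i}(X,\Z)$, which contains the classes of algebraic cycles and also all torsion classes of degree $2i$.

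\begin{conj}[Integral Hodge conjecture for $X$]
The cycle class map $\mathrm{CH}^i(X)\to\mathrm{Hdg}^{2i}(X,\Z)$ is surjective for all $i$.
\end{conj}

There are two main sources of counter-examples. The first is topological and goes back to Atiyah and Hirzebruch \cite{ah}; see also \cite{ben}. It applies to every member of a family, but it needs a higher cohomology operation to act nontrivially. The second is degeneration. It was introduced by Koll\'ar \cite{kol} and has recently reached abelian varieties \cite{egfs}. Benoist and Ottem \cite{bo} used it on the product of an Enriques surface with a very general elliptic curve, and Colliot-Th\'el\`ene \cite{ct} extended their result by means of unramified cohomology. Shen \cite{shen} explained it by the behaviour of vanishing cycles under base change, and replaced the curve by a very general hypersurface of odd dimension. In these products one factor supplies torsion, while the other one has to degenerate. We prove that the degenerating factor can be dispensed with.

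Fix a prime $p$ and write $\HH^*(X)=\HH^*(X,\Z/p)$. Let $\delta:\HH^k(X)\to\HH^{k+1}(X,\Z)$ be the connecting homomorphism, and let $\beta$ be its reduction modulo $p$, the Bockstein. A class in $\HH^*(X)$ is called algebraic if it is the reduction of the class of a cycle. Our starting point is that a nonzero Bockstein produces torsion classes on all powers of $X$, and that these classes can be composed as correspondences.

\begin{defn}\label{def linked}
Let $X$ be a variety of dimension $n$. A \textit{linked pair of codimension $c$} on $X$ consists of classes $x\in\HH^{2c-1}(X)$ and $y\in\HH^{2n-2c}(X)$ such that $\int_X\beta x\cdot y=1$.
\end{defn}

\begin{rmk}
A linked pair exists as soon as $\Z/p$ is a direct summand of $\HH^*(X,\Z)$; see Lemma \ref{lem pair}. It gives two integral Hodge classes on $X^3$, both killed by $p$:
\[
\alpha_1=\delta(x\times y\times y)\in\HH^{4n-2c}(X^3,\Z),\qquad
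\alpha_2=\delta(x\times x\times x)\in\HH^{6c-2}(X^3,\Z).
\]
\end{rmk}

By composing $\alpha_1$ and $\alpha_2$ repeatedly we obtain the following test (Proposition \ref{prop induction}).

\vspace{3mm}
\noindent\textbf{(Non-algebraicity criterion)} \textit{Suppose that $\beta(x\times y^{\times N})$ or $\beta(x^{\times(2N+1)})$ is not algebraic for some $N\geq2$. Then at least one of $\alpha_1$, $\alpha_2$ is not algebraic.}
\vspace{3mm}

So we may work with as many factors as we like. The vanishing cycles at a place above $p$ show that the hypothesis of the criterion is always satisfied when $c=1$.

\begin{thm}[Theorem \ref{thm special}]\label{thm intro special}
Let $X$ be a variety such that $\Z/p$ is a direct summand of $\HH^2(X,\Z)$. Then the integral Hodge conjecture fails for $X\times X\times X$. More precisely, for every linked pair of codimension $1$, at least one of $\alpha_1$, $\alpha_2$ is not algebraic, even modulo $p$.
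\end{thm}

The hypothesis only involves the fundamental group, and nothing is assumed about the reduction of $X$. It holds for every Enriques surface and for every free quotient of a quintic surface by $\Z/5$. It also holds for the classical Beauville surface, which has no deformations at all.

\begin{cor}[Corollary \ref{cor cover}]
Let $X$ be a variety whose fundamental group is finite and nontrivial. Then $X$ has a finite \'etale cover $X'$ such that the integral Hodge conjecture fails for $(X')^k$ for all $k\geq3$.
\end{cor}

For torsion in higher degree we need a model. We say that $X$ has \textit{semistable reduction at $p$} if, for some field isomorphism $\C\cong\C_p$, it is the generic fiber of a proper semistable scheme over the ring of integers of $\C_p$; see Section \ref{sec semistable}. This is the case if $X$ comes from a number field and has good or semistable reduction at one place above $p$. The semistable reduction conjecture predicts that the condition always holds.

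\begin{thm}[Theorem \ref{thm general}]\label{thm intro general}
Let $X$ be a variety with semistable reduction at $p$. If $\Z/p$ is a direct summand of $\HH^k(X,\Z)$ for some $k$, then the integral Hodge conjecture fails for $X\times X\times X$.
\end{thm}

The reason can be stated briefly. A model at $p$ assigns to each class modulo $p$ a weight, which need not be an integer. The Bockstein raises the degree by one, but it does not raise the weight. If $\alpha_1$ and $\alpha_2$ were algebraic, then $\beta x$ would have weight at least $c$ and $x$ would have weight at most $c-\frac12$.

\begin{rmk}
The earlier results closest to ours are those of \cite{bo,ct,shen}, and an example of Sato and Yamazaki \cite{sy} of a surface $S$ for which the conjecture fails on $S\times S$. The idea of testing cycles modulo $p$ against $p$-adic vanishing cycles is due to Bloch and Esnault \cite{be}. The two computations with symbols in Section \ref{sec local} are adapted from Bloch and Kato \cite{bk}. Products of classes of degree one which survive in the function field were used against the integral Hodge conjecture by Diaz \cite{diaz}. Farb, Kisin and Wolfson \cite{fkw} proved non-vanishing results of this kind with prismatic cohomology. Theorem \ref{thm intro general} rests on the $A_{\inf}$-cohomology of Bhatt--Morrow--Scholze \cite{bms} and \v{C}esnavi\v{c}ius--Koshikawa \cite{ck}.
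\end{rmk}

We do not prove that all torsion has this effect. Our arguments use the first Bockstein, so they say nothing if the torsion subgroup of the cohomology is, for instance, a sum of copies of $\Z/p^2$. We also do not know how to remove the model from Theorem \ref{thm intro general}. It remains to decide whether a variety must have torsion-free cohomology if all its powers satisfy the integral Hodge conjecture.

\section{Bockstein classes and vanishing cycles at $p$}

\subsection{An induction on the number of factors}

Let $X$ be a variety of dimension $n$. The Bockstein is a derivation of degree one. It vanishes on $\HH^{2n-1}(X)$, because $\HH^{2n}(X,\Z)$ has no torsion. Hence
\begin{equation}\label{eq parts}
\int_X\beta u\cdot v=(-1)^{k+1}\int_Xu\cdot\beta v,\qquad u\in\HH^k(X),\quad v\in\HH^{2n-k-1}(X).
\end{equation}

\begin{lem}\label{lem pair}
If $\Z/p$ is a direct summand of $\HH^{k+1}(X,\Z)$, then $X$ has a linked pair. If $k=1$, then it has one of codimension $1$.
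\end{lem}

\begin{proof}
A generator of the summand is killed by $p$, so it equals $\delta u$ for some $u\in\HH^k(X)$. It is not divisible by $p$, so $\beta u\neq0$. By Poincar\'e duality there is a class $v$ for which both sides of \eqref{eq parts} are nonzero. Exactly one of $u$, $v$ has odd degree. Take this one for $x$, and a suitable multiple of the other one for $y$.
\end{proof}

Fix a linked pair $(x,y)$ of codimension $c$ and put $z=\beta x$. By \eqref{eq parts} we have
\begin{equation}\label{eq numbers}
\int_Xy\cdot z=1,\qquad\int_X\beta y\cdot x=-1,\qquad\int_Xy\cdot x=\int_X\beta y\cdot z=0.
\end{equation}
The last two integrals vanish because the integrands have odd degree.

Let $U$ and $V$ be varieties. For $a\in\HH^*(U\times X)$ and $b\in\HH^*(X\times V)$, put
\[
a*b=(\pr_{U\times V})_*\big(\pr_{U\times X}^*a\cdot\pr_{X\times V}^*b\big)\in\HH^*(U\times V).
\]
If $a$ and $b$ are algebraic, then so is $a*b$. On decomposable classes we have
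\[
(a'\times a'')*(b'\times b'')=\Big(\int_Xa''\cdot b'\Big)\,a'\times b''.
\]

\begin{lem}\label{lem glue}
For homogeneous classes $u\in\HH^*(U)$ and $v\in\HH^*(V)$ we have
\[
\beta(u\times y)*\beta(x\times v)=\beta(u\times v).
\]
\end{lem}

\begin{proof}
Let $k$ be the degree of $u$. Then
\[
\beta(u\times y)=\beta u\times y+(-1)^ku\times\beta y,\qquad\beta(x\times v)=z\times v-x\times\beta v.
\]
By \eqref{eq numbers}, the composition of these two classes is $\beta u\times v+(-1)^ku\times\beta v$.
\end{proof}

For an odd integer $i\geq1$ and an integer $j\geq0$, put
\[
b(i,j)=\beta\big(x^{\times i}\times y^{\times j}\big)\in\HH^*(X^{i+j}).
\]
Thus $b(1,2)$ and $b(3,0)$ are the reductions of $\alpha_1$ and $\alpha_2$ modulo $p$.

\begin{prop}\label{prop induction}
The following statements hold.

(1) If $b(1,2)$ is algebraic, then $b(1,N)$ is algebraic for all $N\geq2$.

(2) If $b(1,2)$ and $b(3,0)$ are algebraic, then $b(2N+1,0)$ is algebraic for all $N\geq2$.
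\end{prop}

\begin{proof}
Let $j\geq1$. By Lemma \ref{lem glue}, the class $b(i,j)*b(i',j')$ becomes $b(i+i'-1,j+j'-1)$ after a permutation of the factors. So composing with $b(1,2)$ replaces $(i,j)$ by $(i,j+1)$, which gives (1). Composing with $b(3,0)$ replaces $(i,j)$ by $(i+2,j-1)$. We obtain (2) by doing this $N$ times, starting from $(1,N)$.
\end{proof}

We record how these classes will be tested. Let $q:X^{i+j}\to X^{i+j-1}$ be the projection which forgets the first factor. Write $v=x^{\times(i-1)}\times y^{\times j}$, so that $b(i,j)=z\times v-x\times\beta v$. Then \eqref{eq numbers} gives
\begin{equation}\label{eq contract}
q_*\big(\pr_1^*y\cdot b(i,j)\big)=x^{\times(i-1)}\times y^{\times j}.
\end{equation}
It follows that, for every class $e$ of degree $2n-2c+1$ on $X$,
\begin{equation}\label{eq tests}
\int b(1,N)\cdot\big(y\times z^{\times N}\big)=1,\qquad
\int b(2N+1,0)\cdot\big(y\times e^{\times2N}\big)=\pm\Big(\int_Xx\cdot e\Big)^{2N}.
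\end{equation}
Here $e$ may have coefficients in any field of characteristic $p$. Cycles representing $b(1,N)$ and $b(2N+1,0)$ have dimensions
\begin{equation}\label{eq dims}
n-c+Nc\qquad\text{and}\qquad n-c+N(2n-2c+1),
\end{equation}
respectively.

\subsection{Local situation: symbols}\label{sec local}

Fix an algebraically closed and spherically complete extension $C$ of $\Q_p$ with $|C^\times|=\R_{>0}$; see \cite[Chapter 3, \S2]{rob}. Every finite-dimensional normed vector space over $C$ has an orthonormal basis. Fix a field embedding $\C\hookrightarrow C$. We also fix a primitive $p^2$-th root of unity, and use it to identify $\mu_p$ and $\mu_{p^2}$ with $\Z/p$ and $\Z/p^2$.

A \textit{valued field} will mean a field $E\supseteq C$ with a real-valued absolute value which extends that of $C$. We write $\calO_E$, $\fm_E$ and $\tilde E$ for its valuation ring, maximal ideal and residue field. Kummer theory identifies $\HH^1(E,\Z/p)$ with $E^\times/E^{\times p}$. The cup product of the classes of $f_1,\ldots,f_m\in E^\times$ is denoted by $(f_1,\ldots,f_m)\in\HH^m(E,\Z/p)$.

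\begin{lem}\label{lem small symbols}
Let $0<r<1$, and let $m$ be an integer such that $r^m<|p|^2$. Let $E$ be a complete valued field, and let $u_1,\ldots,u_m\in E$ satisfy $|u_i-1|\leq r$. Then $(u_1,\ldots,u_m)=0$.
\end{lem}

\begin{proof}
We may assume that no $u_i$ is equal to $1$. Let $s,t\in\fm_E$ be nonzero and put $g=s(1-t)$. Then
\[
1-g=(1-s)\Big(1+\frac{st}{1-s}\Big).
\]
The Steinberg relations $(1-g,g)=0$ and $(1-s,s)=0$ give
\[
(1-s,1-t)=-\Big(1+\frac{st}{1-s},\,g\Big).
\]
Using this identity $m-1$ times, we find $(u_1,\ldots,u_m)=\pm(1+h,g_2,\ldots,g_m)$ with $|h|\leq r^m<|p|^2$. By Hensel's lemma, $1+h$ is a $p$-th power.
\end{proof}

\begin{lem}\label{lem big symbols}
Let $E$ be a valued field and let $f\in E^\times$ be an element which does not lie in $(1+\fm_E)E^{\times p}$. Then for every $m\geq1$ there are a field $E'\supseteq C$ and $C$-embeddings $\iota_1,\ldots,\iota_m:E\to E'$ such that $(\iota_1f,\ldots,\iota_mf)\neq0$ in $\HH^m(E',\Z/p)$.
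\end{lem}

\begin{proof}
We have $|E^\times|=|C^\times|$, and all elements of $C$ are $p$-th powers. So we may assume that $|f|=1$. The residue class $\tilde f$ is then not a $p$-th power in $\tilde E$. Therefore $\dlog\tilde f\neq0$ in $\Omega^1_{\tilde E}=\Omega^1_{\tilde E/\tilde C}$.

Let $R$ be the $m$-fold tensor power of $\calO_E$ over $\calO_C$. For a finite-dimensional $C$-subspace $V\subseteq E$, the $\calO_C$-module $V\cap\calO_E$ is finite free, because $V$ has an orthonormal basis. The inclusions between these modules are split, since their cokernels are finitely generated and torsion-free. Hence $R$ is also a filtered union of finite free modules along split inclusions. So each nonzero element of $R\otimes C$ can be written as $\lambda u$ with $\lambda\in C^\times$ and $u\in R\setminus\fm_CR$, and $|\lambda|$ does not depend on this expression.

Since $\fm_E=\fm_C\calO_E$, the ring $R/\fm_CR$ is the $m$-fold tensor power of $\tilde E$ over $\tilde C$. It is a domain, because $\tilde C$ is algebraically closed. It follows that $R\otimes C$ is a domain and that $|\lambda u|=|\lambda|$ is a multiplicative norm on it. Its fraction field $E'$ is a valued field whose residue field $\tilde E'$ is the fraction field of $R/\fm_CR$. Let $\iota_j:E\to E'$ be the inclusion of the $j$-th factor. The vector space $\Omega^1_{\tilde E'}$ is the direct sum of the $m$ spaces $\tilde E'\otimes_{\iota_j,\tilde E}\Omega^1_{\tilde E}$. Thus
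\begin{equation}\label{eq wedge}
\dlog(\iota_1\tilde f)\wedge\cdots\wedge\dlog(\iota_m\tilde f)\neq0.
\end{equation}

Write $a\in E'^\times$ as $\lambda u$ with $\lambda\in C^\times$ and $|u|=1$, and put $\omega(a)=\dlog\tilde u$. This is a well-defined homomorphism to $\Omega^1_{\tilde E'}$. We claim that $\omega(a)\wedge\omega(1-a)=0$ for $a\neq0,1$. This is clear if $|a|=|1-a|=1$. If $|a|<1$ or $|1-a|<1$, then one factor is zero. If $|a|>1$, then the two factors are equal. So $\omega$ induces a homomorphism $K^M_m(E')/p\to\Omega^m_{\tilde E'}$. By \eqref{eq wedge}, the Milnor symbol $\{\iota_1f,\ldots,\iota_mf\}$ is nonzero modulo $p$. We conclude by the norm residue theorem of Rost and Voevodsky \cite{voe}, which states that $K^M_m(E')/p\to\HH^m(E',\mu_p^{\otimes m})$ is an isomorphism.
\end{proof}

\subsection{Global situation: analytic spaces}

Let $W$ be a variety of dimension $d$. Let $W^{\an}$ be the Berkovich space of $W_C$, and let $|W|$ be its underlying topological space, which is compact. A point $w\in|W|$ has a complete residue field $\mathcal{H}(w)$, in which the image of the local ring $\calO_w$ is dense. Let $\pi$ be the natural morphism from the \'etale site of $W^{\an}$ to $|W|$. The complex
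\[
\Psi=R\pi_*(\Z/p)
\]
plays the role of the complex of nearby cycles, without the choice of a model. We use the following results of Berkovich \cite[\S\S1.2, 4.2, 7.1]{ber}.
\begin{itemize}
\item There is a natural ring isomorphism $\HH^*(W)\cong\HH^*(|W|,\Psi)$.
\item The stalk of $R^j\pi_*(\Z/p)$ at $w$ is the Galois cohomology group $\HH^j(\mathcal{H}(w),\Z/p)$.
\item We have $\HH^j(|W|,\mathcal{F})=0$ for every abelian sheaf $\mathcal{F}$ and every $j>d$.
\end{itemize}
We say that a class in $\HH^j(W)$ has \textit{level at most $l$} if it comes from $\HH^j(|W|,\tau_{\leq l}\Psi)$. A product of classes of levels at most $l$ and $l'$ has level at most $l+l'$. By the third property,
\begin{equation}\label{eq level}
\text{a class of level at most $l$ and of degree greater than $l+d$ is zero.}
\end{equation}

\begin{defn}
A class $x\in\HH^1(X)$ is \textit{small} if, for every $w\in|X|$, its image in $\mathcal{H}(w)^\times/\mathcal{H}(w)^{\times p}$ is represented by an element of $1+\fm_{\mathcal{H}(w)}$.
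\end{defn}

\begin{prop}\label{prop global}
Let $X$ be a variety and let $x\in\HH^1(X)$.

(1) If $x$ is not small, then for every $m\geq1$ the class $x^{\times m}$ is nonzero on each dense Zariski open subset of $X^m$.

(2) If $x$ is small, then there is an integer $m\geq1$ with the following property. Let $W$ be a variety of dimension $d$ and let $g_1,\ldots,g_N:W\to X$ be morphisms. If $N+\lfloor N/m\rfloor>d$, then
\[
g_1^*(\beta x)\cdots g_N^*(\beta x)=0\quad\text{in }\HH^{2N}(W).
\]
\end{prop}

\begin{proof}
(1) Apply Lemma \ref{lem big symbols} to $E=\mathcal{H}(w)$, where $w$ is a point at which the condition fails. We obtain a morphism $\Spec E'\to X^m$ under which $x^{\times m}$ has nonzero pull-back. So $x^{\times m}$ is nonzero on some local ring of $X^m$. By Bloch--Ogus \cite{blo}, the \'etale cohomology of this local ring with coefficients in $\Z/p$ injects into that of the function field.

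(2) The class $x$ corresponds to a line bundle $L$ with an isomorphism $\phi:L^{\otimes p}\to\calO_X$. Comparing the sequence $\mu_p\to\mu_{p^2}\to\mu_p$ with the Kummer sequence, we see that $\beta x=c_1(L)$ in $\HH^2(X)$. If $s$ generates $L^{\an}$ near $w\in|X|$, then the image of $x$ at $w$ is, up to sign, the class of $\phi(s^{\otimes p})(w)$.

We first choose transition functions for $L^{\an}$ which are close to $1$. The class $x$ is small and $\calO_w$ has dense image in $\mathcal{H}(w)$. So we can multiply $s$ by a unit of $\calO_w$ to achieve $|\phi(s^{\otimes p})-1|<1$ at $w$. By compactness, there are a number $r_0<1$, a finite open cover $\{U_i\}$ of $|X|$, and generators $s_i$ of $L^{\an}$ on $U_i$, such that $|\phi(s_i^{\otimes p})-1|\leq r_0$ on $U_i$. The functions $u_{ij}=s_i/s_j$ satisfy $|u_{ij}^p-1|\leq r_0$ at all points. They have absolute value $1$, so $(u_{ij}-1)^p$ and $u_{ij}^p-1$ differ by at most $|p|$. Hence
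\[
|u_{ij}-1|\leq r:=\max(r_0,|p|)^{1/p}<1.
\]
Choose $m$ such that $r^m<|p|^2$. This number depends only on $X$ and $x$.

Now let $W$ be given. Let $\calU\subset\calO^\times$ be the sheaf on $|W|$ of analytic functions $u$ such that $|u-1|\leq r$ at all points. The Kummer sequence gives a morphism $\calO^\times[-1]\to\Psi$ in the derived category. Let $\kappa:\calU[-1]\to\Psi$ be its restriction. The pulled-back cocycle $(g_h^*u_{ij})$ shows that each class $g_h^*(\beta x)$ lies in the image of
\[
\kappa:\HH^1(|W|,\calU)\longrightarrow\HH^2(W).
\]
In particular it has level at most $1$. A product of $m$ of these classes comes from the morphism
\[
\kappa^m:\calU[-1]\otimes^L\cdots\otimes^L\calU[-1]\longrightarrow\Psi.
\]
The source lies in degrees at most $m$, and its cohomology sheaf in degree $m$ is $\calU^{\otimes m}$. On the stalk at $w$, the induced map $\calU^{\otimes m}\to R^m\pi_*(\Z/p)$ sends $u_1\otimes\cdots\otimes u_m$ to $\pm(u_1(w),\ldots,u_m(w))$. This is zero by Lemma \ref{lem small symbols}. Therefore $\kappa^m$ factors through $\tau_{\leq m-1}\Psi$, and the product of $m$ classes has level at most $m-1$.

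By grouping the factors in blocks of length $m$, we see that the product of all $N$ classes has level at most $N-\lfloor N/m\rfloor$. Its degree is $2N$, so it vanishes by \eqref{eq level}.
\end{proof}

\subsection{Global situation: semistable models}\label{sec semistable}

This subsection is only needed for Theorem \ref{thm intro general}. We identify $\C$ with $F=\C_p$. Let $\calO$ be the ring of integers of $F$ and let $k$ be its residue field. Let $\calO^\flat\subset F^\flat$ be the tilts, and let $A_{\inf}=W(\calO^\flat)$, with Frobenius $\varphi$. As in \cite{bms}, put $\mu=[\epsilon]-1$, where $\epsilon$ is a compatible system of primitive $p$-power roots of unity, and put $\tilde\xi=\varphi(\mu)/\mu$. The image of $\mu$ in $\calO^\flat$ is again denoted by $\mu$. It satisfies $0<|\mu|<1$, and the image of $\tilde\xi$ is $\mu^{p-1}$. For a complex $D$ we write $D/p=D\otimes^L_{\Z}\Z/p$.

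A \textit{model} of a variety $W$ is a proper flat $\calO$-scheme $\calW$ with generic fiber $W$. It is \textit{semistable} if it is \'etale locally \'etale over schemes of the form
\[
\Spec\calO[t_0,\ldots,t_r,t_{r+1}^{\pm1},\ldots,t_d^{\pm1}]/(t_0\cdots t_r-p^a),\qquad a\in\Q_{>0}.
\]

Let $\calW$ be any model. Let $\nu$ be the morphism from the pro-\'etale site of the adic space of $W$ to the \'etale site of the $p$-adic completion of $\calW$. The latter is the \'etale site of the special fiber $\calW_k$. Put
\[
K_{\calW}=R\nu_*\mathbb{A}_{\inf},\qquad A\Omega_{\calW}=L\eta_\mu K_{\calW}.
\]
We recall the definition of $L\eta_\mu$. If a complex $K^\bullet$ has no $\mu$-torsion, then $L\eta_\mu K^\bullet$ is represented by the subcomplex $\eta_\mu K^\bullet\subseteq K^\bullet[1/\mu]$ with terms
\[
(\eta_\mu K)^j=\{a\in\mu^jK^j:\ da\in\mu^{j+1}K^{j+1}\}.
\]
The functor $L\eta_\mu$ is lax monoidal and commutes with inverse images \cite[\S6]{bms}.

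By Scholze's primitive comparison theorem (\cite[Theorem 5.1]{sch}, \cite[Theorem 5.7]{bms}), the kernel and cokernel of
\begin{equation}\label{eq primitive}
\HH^j(W)\otimes\calO^\flat\longrightarrow\HH^j(\calW_k,K_{\calW}/p)
\end{equation}
are killed by the maximal ideal of $\calO^\flat$. Inverting $\mu$ therefore gives a map
\[
\HH^j(\calW_k,A\Omega_{\calW}/p)\longrightarrow\HH^j(\calW_k,K_{\calW}/p)[1/\mu]=\HH^j(W)\otimes F^\flat.
\]
We denote its image by $M^j(\calW)$. It is an $\calO^\flat$-submodule which spans the target over $F^\flat$. We extend $\beta$ and $\int_W$ linearly to $\HH^*(W)\otimes F^\flat$.

\begin{lem}\label{lem trace}
For arbitrary models the following statements hold.

(1) The modules $M^*(\calW)$ are preserved by cup products, by pull-back along morphisms of models, and by $\beta$.

(2) If $\dim W=d$, then $\int_WM^{2d}(\calW)\subseteq\mu^d\calO^\flat$.

(3) Let $\calX$ be a model of $X$, and let $Z$ be a cycle of dimension $d$ on $X^N$. Then
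\[
\int_{X^N}[Z]\cdot(a_1\times\cdots\times a_N)\in\mu^d\calO^\flat\qquad\text{for all }a_1,\ldots,a_N\in M^*(\calX).
\]
\end{lem}

\begin{proof}
(1) The first two assertions follow from the properties of $L\eta_\mu$ recalled above. The triangle $A\Omega_{\calW}/p\to A\Omega_{\calW}/p^2\to A\Omega_{\calW}/p$ has an $A_{\inf}$-linear connecting map. After inverting $\mu$ this is the connecting map of the same triangle for $K_{\calW}$. Under \eqref{eq primitive} the latter corresponds to $\beta\otimes1$.

(2) The complex $K_{\calW}$ has no cohomology in negative degrees, and its cohomology sheaf in degree zero has no $\mu$-torsion. So it is represented by a complex $K^\bullet$ in nonnegative degrees which has no $\mu$-torsion. Then $\eta_\mu K^\bullet\subseteq K^\bullet$. The composition
\[
\eta_\mu K^\bullet\longrightarrow K^\bullet\longrightarrow K^\bullet/\mu^dK^\bullet
\]
is zero in degrees $j\geq d$. Hence it factors through a complex $D$ which lies in degrees at most $d-1$. The scheme $\calW_k$ has dimension $d$ over an algebraically closed field of characteristic $p$, so its $p$-cohomological dimension is at most $d$ \cite[Expos\'e X, \S5]{sga}. This gives $\HH^{2d}(\calW_k,D/p)=0$.

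It follows that every element of $\HH^{2d}(\calW_k,A\Omega_{\calW}/p)$ becomes divisible by $\mu^d$ in $\HH^{2d}(\calW_k,K_{\calW}/p)$. By \eqref{eq primitive}, the image of the latter group in $\HH^{2d}(W)\otimes F^\flat=F^\flat$ is carried into $\calO^\flat$ by every element of the maximal ideal. So this image is $\calO^\flat$.

(3) We may assume that $Z$ is an irreducible subvariety. Let $W\to Z$ be a resolution. Choose any model $\calW'$ of $W$, and let $\calW$ be the closure in $\calW'\times_{\calO}\calX^N$ of the graph of $W\to X^N$. This is a model of $W$ with $N$ morphisms to $\calX$. Now apply (1) and (2).
\end{proof}

The lemma puts no condition on the model of $Z$. We only need a good model of $X$ itself, where it provides Poincar\'e duality.

\begin{prop}\label{prop duality}
Let $\calX$ be a semistable model of a variety $X$ of dimension $n$. Then each $M^j(\calX)$ is a finite free $\calO^\flat$-module, and $(a,b)\mapsto\int_Xa\cdot b$ is a perfect pairing
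\[
M^j(\calX)\times M^{2n-j}(\calX)\longrightarrow\mu^n\calO^\flat.
\]
\end{prop}

\begin{proof}
Write $A\Omega=A\Omega_{\calX}$ and $M^j=M^j(\calX)$. We use the following results of \v{C}esnavi\v{c}ius and Koshikawa \cite[\S\S3--4]{ck}. For smooth models they are contained in \cite{bms}.
\begin{itemize}
\item The complex $R\Gamma(\calX_k,A\Omega)$ is perfect over $A_{\inf}$.
\item Locally, $A\Omega$ is obtained by applying $L\eta_\mu$ to a continuous cohomology complex of the group $\Z_p^n$. In particular, its cohomology sheaves lie in degrees $0,\ldots,n$.
\item The complex $A\Omega/\tilde\xi$ is an algebra over the structure sheaf of the completion of $\calX$. Up to twists by free $\calO$-modules of rank one, its cohomology algebra is the exterior algebra on the locally free sheaf $\Omega^1_{\log}$ of logarithmic differentials.
\end{itemize}

Put $P=R\Gamma(\calX_k,A\Omega/p)$, which is a perfect complex over $\calO^\flat$. Put $G=A\Omega\otimes^L_{A_{\inf}}k$, so that $P\otimes^Lk=R\Gamma(\calX_k,G)$. The cohomology sheaves of $G$ are the restrictions of the sheaves $\Omega^j_{\log}$ to $\calX_k$. The top one is the dualizing sheaf $\omega$ of $\calX_k$. Multiplication, followed by the projection $G\to\omega[-n]$, defines a morphism $G\to R\mathcal{H}om(G,\omega[-n])$. On cohomology sheaves it is given by the wedge product, so it is an isomorphism.

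The scheme $\calX_k$ is connected and reduced. By Serre duality, $P\otimes^Lk$ has no cohomology above degree $2n$, its cohomology in degree $2n$ is one-dimensional, and the cup product into this degree is a perfect pairing. By Nakayama's lemma, $P$ has no cohomology above degree $2n$, and $T=\HH^{2n}(P)$ is cyclic. Since $T[1/\mu]\neq0$, the module $T$ is free of rank one. The morphism of perfect complexes
\[
P\longrightarrow R\Hom(P,T[-2n])
\]
given by the product is an isomorphism, because it becomes one over $k$. The module $\HH^j(P)$ is finitely presented over the valuation ring $\calO^\flat$, and $M^j$ is its quotient by torsion. Hence $M^j$ is finite free, and the pairing $M^j\times M^{2n-j}\to M^{2n}=T$ is perfect.

It remains to identify $\int_XM^{2n}=\gamma\calO^\flat$. Lemma \ref{lem trace} gives $|\gamma|\leq|\mu|^n$. The Frobenius is a semilinear automorphism of $K_{\calX}$, and it acts as $1\otimes\varphi$ on $\HH^{2n}(X)\otimes F^\flat$. It carries $A\Omega$ isomorphically onto
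\[
L\eta_{\varphi(\mu)}K_{\calX}=L\eta_{\tilde\xi}A\Omega.
\]
Since $A\Omega$ lies in degrees $0,\ldots,n$, multiplication by $\tilde\xi^n$ on it factors through the natural morphism $L\eta_{\tilde\xi}A\Omega\to A\Omega$; see \cite[\S6]{bms}. So $\mu^{(p-1)n}M^{2n}\subseteq\varphi(M^{2n})$, that is, $|\mu|^{(p-1)n}|\gamma|\leq|\gamma|^p$. This gives $|\gamma|\geq|\mu|^n$.
\end{proof}

\section{Counter-examples to the integral Hodge conjecture}

Let $X$ be a variety of dimension $n$ with a linked pair $(x,y)$, and let $z=\beta x$. The classes $\alpha_1$ and $\alpha_2$ are torsion classes of even degree, hence integral Hodge classes. We show that their reductions $b(1,2)$ and $b(3,0)$ cannot both be algebraic. Together with Lemma \ref{lem pair}, this proves the theorems of the introduction.

\subsection{Special case: torsion line bundles}

\begin{thm}\label{thm special}
Let $(x,y)$ be a linked pair of codimension $1$ on a variety $X$.

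(1) If $x$ is small, then $b(1,2)$ is not algebraic.

(2) If $x$ is not small, then $b(5,0)$ is not algebraic.

\noindent In both cases, at least one of the classes $\alpha_1$, $\alpha_2$ on $X^3$ is not algebraic, even modulo $p$.
\end{thm}

\begin{proof}
(1) Suppose that $b(1,2)$ is algebraic. Let $m$ be as in Proposition \ref{prop global} (2), and choose $N\geq\max(2,mn)$. By Proposition \ref{prop induction} and \eqref{eq dims}, the class $b(1,N)$ is represented by a cycle $Z$ of dimension $N+n-1$ on $X^{N+1}$. Let $W$ be a resolution of a component of $Z$. We have
\[
N+\lfloor N/m\rfloor\geq N+n>\dim W.
\]
So $1\times z^{\times N}$ pulls back to zero on $W$. It follows that $\int[Z]\cdot(y\times z^{\times N})=0$, which contradicts \eqref{eq tests}.

(2) Suppose that $b(5,0)\in\HH^6(X^5)$ is represented by a cycle $Z$ of codimension $3$. We have $n\geq2$, since the cohomology of $X$ has torsion. Let $\iota:\Sigma\hookrightarrow X$ be a smooth surface cut out by $n-2$ very ample divisors. By the weak Lefschetz theorem, $y=\iota_*y_0$ for some $y_0\in\HH^2(\Sigma)$. The pull-back of $[Z]$ to $\Sigma\times X^4$ is the class of a cycle $Z'$ of codimension $3$. By \eqref{eq contract} and the projection formula,
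\[
x^{\times4}=(\pr_{X^4})_*\big(\pr_\Sigma^*y_0\cdot[Z']\big).
\]
The cycle $Z'$ has dimension $4n-1$, so the image of its support is a proper closed subset of $X^4$. The class $x^{\times4}$ vanishes on the complement. This contradicts Proposition \ref{prop global} (1).

The last assertion follows from (1), (2) and Proposition \ref{prop induction} (2) with $N=2$.
\end{proof}

\begin{cor}\label{cor cover}
If $\Z/p$ is a direct summand of $\HH^2(X,\Z)$, then the integral Hodge conjecture fails for $X^k$ for all $k\geq3$. If $X$ is a variety with finite nontrivial fundamental group, then this applies to a finite \'etale cover of $X$.
\end{cor}

\begin{proof}
A non-algebraic class on $X^3$ remains non-algebraic after pull-back to $X^k$, since it is recovered by restriction to $X^3\times\{\mathrm{point}\}$. For the second statement, let $X'\to X$ be the cover given by a subgroup of prime order $p$. Then $\HH_1(X',\Z)=\Z/p$. So the torsion subgroup of $\HH^2(X',\Z)$, which is a direct summand, is $\Z/p$.
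\end{proof}

\subsection{General case: torsion in any degree}

\begin{thm}\label{thm general}
Let $X$ be a variety with semistable reduction at $p$, and let $(x,y)$ be a linked pair of any codimension $c$ on $X$. Then at least one of the classes $\alpha_1$, $\alpha_2$ on $X^3$ is not algebraic, even modulo $p$.
\end{thm}

\begin{proof}
Let $\calX$ be a semistable model and write $M^j=M^j(\calX)$. The module $M^{2c-1}$ is finite free over the valuation ring $\calO^\flat$. So there is a nonzero $\lambda\in F^\flat$ such that $\lambda x$ is part of a basis of it. By Proposition \ref{prop duality}, there is an element $e\in M^{2n-2c+1}$ with
\[
\int_Xx\cdot e=\mu^n/\lambda.
\]
By Lemma \ref{lem trace} (1) we have $\lambda z=\beta(\lambda x)\in M^{2c}$. Choose also a nonzero $\theta\in F^\flat$ such that $\theta y\in M^{2n-2c}$.

Suppose that $b(1,2)$ and $b(3,0)$ are both algebraic. By Proposition \ref{prop induction}, so are $b(1,N)$ and $b(2N+1,0)$ for all $N\geq2$. We apply Lemma \ref{lem trace} (3) to the first class and $\theta y\times(\lambda z)^{\times N}$, and to the second class and $\theta y\times e^{\times2N}$. In view of \eqref{eq tests} and \eqref{eq dims}, we obtain
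\[
|\theta|\,|\lambda|^N\leq|\mu|^{n-c+Nc},\qquad
|\theta|\,\big(|\mu|^n/|\lambda|\big)^{2N}\leq|\mu|^{n-c+N(2n-2c+1)}.
\]
Take $N$-th roots and let $N$ tend to infinity. The first inequality gives $|\lambda|\leq|\mu|^c$, and the second one gives $|\lambda|^2\geq|\mu|^{2c-1}$. Hence $|\mu|^{2c-1}\leq|\mu|^{2c}$. This is impossible, because $0<|\mu|<1$.
\end{proof}

\end{document}
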